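# Unique continuation fails for the vacuum Einstein equations, across timelike hyperplanes and from anti-de Sitter infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least four we construct a smooth vacuum spacetime that is exactly Minkowskian on one side of an entire timelike hyperplane and is not flat near any point of it. We also construct a vacuum metric with negative cosmological constant that has the Fefferman–Graham expansion of pure anti-de Sitter space, to all orders and along the whole Poincaré boundary, but is not anti-de Sitter near any boundary point. In both cases the boundary data are maximally symmetric, and none of their infinitesimal symmetries extends. Thus the convexity hypotheses in the known unique continuation theorems cannot be removed. This answers a question of Guisset and Shao.

## 1. Introduction

### 1.1. Previous results

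Do the Cauchy data of a vacuum metric on a timelike boundary, finite or at conformal infinity, determine the metric nearby? Do symmetries of the data extend?

Chruściel and Delay [CD], following Riemannian work of Biquard [B] and Anderson–Herzlich [AH], showed that both answers are yes for stationary metrics. Without stationarity, the known theorems require convexity.

- At a finite timelike boundary, Alexakis [A] proved unique continuation, and Ionescu–Klainerman [IK] proved extension of Killing fields, under strong pseudoconvexity.
- At anti-de Sitter (AdS) infinity, Holzegel and Shao [HS] proved both statements on boundary domains satisfying the generalised null convexity criterion (GNCC) of Chatzikaleas–Shao [CS]. See also McGill [McG].

The known timelike counterexamples concern other equations. Alinhac–Baouendi [AB] constructed them for linear wave equations with a potential chosen for the purpose. Guisset–Shao [GS] extended this to AdS backgrounds, and [LLZ] gives real-valued examples. Métivier [Mé] showed that Holmgren's theorem fails for certain specially designed nonlinear equations. For the Einstein equations, the counterexample in [IK] is across a null hypersurface, where uniqueness already fails for the flat wave equation.

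Guisset and Shao [GS, §1.3] ask whether counterexamples exist for the exact vacuum equations when the GNCC fails. They note that the question is open even for a fixed nonlinear wave equation. We construct such counterexamples.

### 1.2. The new result

Let $n\ge3$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. On $Z=\mathbb R_x\times\mathbb R_t\times\mathbb T^{n-1}_{y'}$ write $y=(t,y')$, and put
$$\eta=dx^2-dt^2+|dy'|^2,\qquad \Sigma=\{x=0\},\qquad \Omega=\{0<x<1,\ x|t|<2\}.$$
Thus $\Omega$ is a one-sided neighbourhood of all of $\Sigma$.

**Theorem 1.** *Let $\kappa\in\{0,1\}$. There is a smooth symmetric 2-tensor $u$ on $Z$, vanishing for $x\le0$ and as small as we please in any given $C^s$ norm, such that $g=x^{-2\kappa}(\eta+u)$ has the following properties.*

**(a)** $\operatorname{Ric}(g)=-\kappa n\,g$ *in $\Omega$.*

**(b)** *Every neighbourhood of every point of $\Sigma$ contains points of $\Omega$ where the Weyl tensor of $g$ is nonzero.*

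**(c)** *If $U\subset Z$ is open and $X$ is a Killing field of $g$ on $U\cap\Omega$ that is $C^1$ up to $U\cap\Sigma$, then $X=0$ on $U\cap\Sigma$.*

Lifting to the universal cover gives the following.

**Corollary 2.** *There is a smooth Ricci-flat metric on a neighbourhood of the half-space $\{x\le0\}\subset\mathbb R^{1,n}$ that equals $\eta$ on the half-space and is not flat near any point of $\{x=0\}$. No nonzero Killing field of the half-space extends across any boundary point.*

**Corollary 3.** *There is a solution of $\operatorname{Ric}(g)=-ng$, with smooth conformal boundary $\mathbb R^{1,n-1}$, whose Fefferman–Graham expansion is that of pure AdS to all orders, but which is not locally AdS near any boundary point. Its boundary metric is flat and its boundary stress tensor is zero, yet no nonzero conformal Killing field of the boundary extends to a Killing field, even locally.*

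Both examples lie exactly at the threshold of the known theorems (§9). Uniqueness is restored if the half-space is replaced by $\{x\le\varepsilon t^2\}$. It is also restored if the Poincaré boundary is replaced by any neighbourhood of its closure in $\mathbb R\times S^{n-1}$.

Like the results of [CD] and [HS], Theorem 1 concerns a neighbourhood of the boundary. We make no claim about complete bulk spacetimes, or about arbitrary backgrounds on which convexity fails.

### 1.3. Method

By Holmgren's theorem there is no linearised counterexample, so the mechanism has to be nonlinear.

Suppose we have an approximate solution that equals the model for $x<1/k$. The obstruction to correcting it without disturbing that region lies in the evanescent modes, those with spacelike tangential frequency. These are exactly the frequencies carried by null dust moving parallel to $\Sigma$. A thin layer of dust just below $x=1/k$ can therefore cancel the obstruction. We replace the dust by weak high-frequency gravitational waves with the same backreaction. The resulting error is smaller, and the next layer cancels it. The layers accumulate at $\Sigma$.

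That high-frequency waves act as null dust goes back to Isaacson [I] and Choquet-Bruhat [CB]. Many-phase constructions are due to Huneau–Luk [HL] and Touati [T]. Cancelling errors by quadratic oscillations, and smoothing at each step, are ideas of Nash [N]. Accumulating layers appear in [AB]. The parametrix in §4 follows Duistermaat–Hörmander [DH], and the auxiliary cone in §2 was suggested by the gauge of Kovács–Reall [KR].

## 2. Conventions and an extended system

A field *lives in* $x\ge a$ if it vanishes for $x<a$. We write $\|\cdot\|_s$ for the $H^s(\Omega)$ norm of its components.

The symbol $K(j)$ denotes a quantity of the form $\exp(Cj^C)$, where $C=C(n)$ may change from line to line. Subscripts, as in $K_s(j)$, indicate further dependence of $C$. A product of $j$ copies of $K(j)$ is again of this form.

In the coordinates $(x,xt,y')$, the set $\Omega$ is a rectangle times a torus. Seeley's extension [S] therefore gives a linear extension operator $\operatorname{Ext}$ with the following property. If $f$ lives in $x\ge1/j$, then $\operatorname{Ext}f$ is supported in $\{1/j\le x\le2,\ |t|\le3j\}$, and $\|\operatorname{Ext}f\|_{H^s(Z)}\le K_s(j)\|f\|_s$.

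Put $\bar g=\eta+u$ and $\Lambda=-\kappa n(n-1)/2$, and let $G$ be the Einstein tensor. The conformal transformation law gives
$$G(g)+\Lambda g=G(\bar g)+\frac{\kappa(n-1)}x\big(\bar\nabla^2x-\bar g\,\Box_{\bar g} x\big)+\frac{\kappa n(n-1)}{2x^2}\big(|dx|_{\bar g}^2-1\big)\bar g .$$
Let $\mathcal E(u)$ be this tensor with its indices raised by $\bar g$. Then $\mathcal E(0)=0$, and the Bianchi identity reads $\operatorname{Div}_u\mathcal E(u)=0$, where
$$(\operatorname{Div}_uT)^\nu=\bar\nabla_\mu T^{\mu\nu}-\frac\kappa x\big((n-1)T^{x\nu}-\bar g^{x\nu}\operatorname{tr}_{\bar g}T\big).$$
Unless stated otherwise, we move indices with $\eta$. The linearisation $L=\mathcal E'(0)$ is
$$Lv=G'v+\frac{\kappa(n-1)}x(h-\eta\operatorname{tr}h)-\frac{\kappa n(n-1)}{2x^2}v_{xx}\,\eta, \tag{1}$$
where $2h_{\mu\nu}=\partial_xv_{\mu\nu}-\partial_\mu v_{x\nu}-\partial_\nu v_{x\mu}$ and
$$2(G'v)_{\mu\nu}=-\Box v_{\mu\nu}+\partial_\mu\partial^\alpha v_{\alpha\nu}+\partial_\nu\partial^\alpha v_{\alpha\mu}-\partial_\mu\partial_\nu\operatorname{tr}v-\eta_{\mu\nu}(\partial^\alpha\partial^\beta v_{\alpha\beta}-\Box\operatorname{tr}v).$$

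To avoid compatibility conditions on error terms, we add an unknown vector field $H$. Let $\hat\eta^{\mu\nu}=\operatorname{diag}(1,-4,\dots,-4)$. Then $\hat\Box=\partial_x^2-4(\partial_t^2+\Delta_{y'})$ is a wave operator with $x$ as its time variable. Set
$$(\mathcal GH)^{\mu\nu}=\hat\eta^{\mu\alpha}\partial_\alpha H^\nu+\hat\eta^{\nu\alpha}\partial_\alpha H^\mu-\hat\eta^{\mu\nu}\partial_\alpha H^\alpha,\qquad F(u,H)=\mathcal E(u)+\mathcal GH .$$
Note that $\partial_\mu(\mathcal GH)^{\mu\nu}=\hat\Box H^\nu$. The linearisation of $F$ is $\mathcal L_u(v,H)=\mathcal E'(u)v+\mathcal GH$.

**Lemma 4.** *Let $u,H$ be smooth on $Z$ and live in $x\ge0$, with $u$ small. If $F(u,H)=0$ in $\Omega$, then $H=0$ and $\mathcal E(u)=0$ in $\Omega$.*

*Proof.* Fix $(x_0,t_0)$ with $0<x_0<1$ and $x_0|t_0|<2$. For small $\varepsilon>0$, the region $\{0<x\le x_0,\ |t-t_0|\le2(x_0-x)+\varepsilon\}$ lies in $\Omega$. There the Bianchi identity gives $|\hat\Box H|\le Cx^{-1}|\partial H|$. Hence the energy $e(x)$ of $H$ on the $x$-slices of the region satisfies $e'\le Ce/x$. Since $e$ vanishes to infinite order at $0$, it vanishes identically. ∎

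## 3. The model linear problem with a layer of dust

For a tangential covector $\xi=\xi_0dt+\xi'\cdot dy'$, write $\xi^2=|\xi'|^2-\xi_0^2$, and let $|\xi|$ be its Euclidean norm. Let $\Xi_j$ be the lattice given by $\xi_0\in(2^{1/4}j)^{-1}\mathbb Z$ and $\xi'\in\mathbb Z^{n-1}$. The corresponding period in $t$ exceeds $6j$. For $0\ne\xi\in\Xi_j$, the number $\xi^2|\xi|^2=|\xi'|^4-\xi_0^4$ is a nonzero integer multiple of $1/(2j^4)$. Thus
$$|\xi^2|\ge(2j^4|\xi|^2)^{-1}. \tag{2}$$

A tangential symmetric tensor is *TT at $\xi$* if it is trace-free and transverse to $\xi$. We normalise tangential null covectors as $l=dt+\omega\cdot dy'$, with $\omega\in S^{n-2}$.

In a Lorentzian vector space the squares of null covectors span the trace-free symmetric tensors, because a quadratic form vanishing on the null cone is a multiple of the metric. We use this twice.

First, fix a basis $l^1\otimes l^1,\dots,l^{n_0}\otimes l^{n_0}$ of the trace-free tangential symmetric tensors, and set
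$$\sigma_*=\sum_{a=1}^{n_0}l^a\otimes l^a .$$

Second, if $\xi^2>0$, the tangential orthogonal complement of $\xi$ is Lorentzian. So the TT tensors at $\xi$ have a basis of squares $l\otimes l$ with $l\perp\xi$. Fix such a basis for one unit covector. Transport it to each spacelike $\xi$ by a Lorentz transformation of norm $O(|\xi|/\sqrt{\xi^2})$, and renormalise. The coefficients of a TT tensor $T$ in the resulting basis are $O(|\xi|^4(\xi^2)^{-2}|T|)$.

Let $\mathcal S_k$ be the vector space of sums
$$\sigma(y)=\sum_Jc_J\cos(\xi_J\cdot y+\varphi_J)\,l_J\otimes l_J,\qquad c_J\ge0,\quad \sum_Jc_J(1+|\xi_J|)<\infty. \tag{3}$$
Here $J$ runs over the pairs $(\xi_J,l_J)$ with $\xi_J\in\Xi_2\cup\dots\cup\Xi_{k+1}$ spacelike and $l_J\otimes l_J$ in the basis chosen for $\xi_J$. Let $|\sigma|_{\mathcal S}$ be the infimum of $\sum c_J(1+|\xi_J|)$ over all such representations.

Put $m(x)=x^{-\kappa(n-1)}$ and $\mathcal D=m^{-1}\partial_x\,m\,\partial_x$. Fix nonnegative profiles
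$$\beta_k\in C_c^\infty\big((\tfrac1{k+2},\tfrac1{k+1})\big),\qquad\int m\beta_k^2\,dx=1,\qquad\|\beta_k\|_{C^s}\le K_s(k).$$

**Lemma 5.** *There is an integer $\ell=\ell(n)$ with the following property. Let $2\le j\le k+1$, and let $E\in H^\ell(\Omega)$ live in $x\ge1/j$. Then there are $V=(v,H)$ living in $x\ge1/(k+2)$ and $\sigma\in\mathcal S_k$, depending linearly on $E$, such that $\mathcal L_0V=E+\beta_k^2\sigma$ and*
$$|\sigma|_{\mathcal S}\le K(j)\|E\|_\ell,\qquad\|V\|_{H^5(\Omega\cap\{x>1/i\})}\le K(i)K(j)\|E\|_\ell\quad\text{for all }i\ge2 .$$
*The constants do not depend on $k$.*

*Proof.* Periodise $\operatorname{Ext}E$ in $t$, with the period dual to $\Xi_j$. This does not change it on $\Omega$. The equation $\operatorname{Div}_0\mathcal GH=\operatorname{Div}_0E$ is a wave equation with time $x$. Solve it for $1/j\le x\le1$ with zero initial data, and extend by zero. The energy estimates cost a factor $K(j)$. Then $E_1=E-\mathcal GH$ lives in $x\ge1/j$ and satisfies $\operatorname{Div}_0E_1=0$. Also $\operatorname{Div}_0(\beta_k^2\sigma)=0$ for every $\sigma\in\mathcal S_k$.

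It suffices to solve the tangential components of $Lv=E_1+\beta_k^2\sigma$, with $v=0$ for small $x$. Indeed, the residual $R$ then satisfies $\operatorname{Div}_0R=0$. This gives homogeneous linear ODEs in $x$, first for $R^{xa}$ and then for $R^{xx}$, so $R=0$.

We take $v$ tangential and treat each frequency $\xi\in\Xi_j$ separately. For $\xi=0$, formula (1) gives $-2(Lv)_{\tan}=\mathcal D(v-\eta_{\tan}\operatorname{tr}v)$, and we integrate twice.

For $\xi\ne0$, put $\pi=\eta_{\tan}-\xi\otimes\xi/\xi^2$ and decompose
$$v=v^{TT}+\xi\odot Y+\alpha_1\pi+\alpha_2\,\xi\otimes\xi/\xi^2,\qquad Y\perp\xi,$$
where $A\odot B=A\otimes B+B\otimes A$. By (1),
$$\begin{aligned}-2(Lv)_{\tan}={}&(\mathcal D-\xi^2)v^{TT}+\xi\odot\mathcal DY-(n-1)(\mathcal D\alpha_1)\,\xi\otimes\xi/\xi^2\\&+\big[(n-2)(\xi^2-\mathcal D)\alpha_1-\mathcal D\alpha_2\big]\pi .\end{aligned}$$
We find $Y$, $\alpha_1$ and then $\alpha_2$ by integrating from $x=1/j$. If $\xi^2<0$, the equation for $v^{TT}$ is oscillatory, and we solve it from $x=1/j$ as well. By (2) and the ODE energy estimate, these operations cost $K(j)$ times a fixed power of $1+|\xi|$.

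The remaining case is $\xi^2>0$. Let $e(x)$ be the TT part of the Fourier coefficient of $E_1$. We must solve
$$(\mathcal D-\xi^2)v^{TT}=-2(e+\beta_k^2\hat\sigma),$$
where the constant TT tensor $\hat\sigma$ is at our disposal. Let $\psi$ solve the scalar homogeneous equation with $\psi(1)=0$ and $\psi'(1)=-1$. It is positive and decreasing on $(0,1)$. Choose
$$\hat\sigma=-\int_0^1 m\psi e\,dx\Big/\int_0^1 m\psi\beta_k^2\,dx .$$
The support of $\beta_k$ lies to the left of that of $e$, so $|\hat\sigma|\le\int m|e|$.

By Green's identity, the solution that vanishes for small $x$ also vanishes at $x=1$. Pair the equation componentwise with $\overline{v^{TT}}$ and integrate. Since $m\ge1$, we obtain
$$\sup|v^{TT}|^2\le\int m|\partial_xv^{TT}|^2\le4\sup|v^{TT}|\int m|e| .$$
This bound is uniform in $\xi$ and $k$. The ODE then bounds the higher derivatives on $x>1/i$. They involve $\beta_k$ only if $i>k+1$, and in that case its derivatives are bounded by $K(i)$.

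For $\ell$ large we can sum over $\xi$. Taking real parts finishes the proof. ∎

## 4. A one-sided parametrix

For a given $u$, write $[E]_s=\|E\|_s+\|u\|_{C^{s+3}(Z)}\|E\|_0$.

**Lemma 6.** *There are $r\ge6$ and $\varepsilon_0>0$, depending only on $n$, with the following property. Suppose $u\in H^\infty(Z)$ lives in $x\ge0$ and satisfies $|\partial^\alpha u|\le\varepsilon_0\min(1,|x|^5)$ for $|\alpha|\le r$. Then for each $j\ge1$ there are linear operators $P_j,R_j$, defined on $L^2$ fields living in $x\ge1/j$ and with values living in $x\ge1/(j+1)$, such that*
$$\mathcal L_uP_jE=E-R_jE,\qquad\|R_jE\|_\ell\le K(j)\|E\|_0,\qquad\|P_jE\|_s\le K_s(j)[E]_s\quad(s\ge0).$$

*Proof.* For $j=1$ the field $E$ vanishes on $\Omega$, and we take $P_1=R_1=0$. Let $j\ge2$.

**Step 1: reduction to a scalar principal part.** For a symmetric contravariant tensor $W$, put $Y^\nu=\partial_\mu W^{\mu\nu}$ and $h=\hat\Box W-\mathcal GY$. Then $\partial_\mu h^{\mu\nu}=0$. Lowering indices with $\bar g$, define
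$$\mathcal N_uW=\Big(-2h+\tfrac2{n-1}(\operatorname{tr}_{\bar g}h)\,\bar g,\ \ \bar g^{\mu\nu}\partial_\mu\partial_\nu Y\Big).$$
The trace reversal of the first component is $-2h$, which is divergence-free. Therefore
$$\mathcal L_u\mathcal N_uW=\bar g^{\mu\nu}\partial_\mu\partial_\nu(h+\mathcal GY)+\dots=\bar g^{\mu\nu}\partial_\mu\partial_\nu\hat\Box W+\dots,$$
where the dots denote terms of order at most three in $W$.

**Step 2: a first-order operator.** Let $u_j=\chi(jx)u$, where $\chi=1$ on $(-\infty,3]$ and $\chi=0$ on $[4,\infty)$. Then $\|u_j\|_{C^1}\le C\varepsilon_0j^{-4}$. Let $\mathcal P$ be the operator $\mathcal L_{u_j}\mathcal N_{u_j}$, with the coefficient $1/x$ smoothly cut off below $x=1/(j+1)$. With $D=-i\partial$, set $A=\mathcal P\langle D\rangle^{-3}$ on $Z$. Its principal symbol is real and scalar:
$$a(z,\zeta)=q\hat q\,|\zeta|^{-3},\qquad q=(\eta+u_j)^{\mu\nu}\zeta_\mu\zeta_\nu,\qquad\hat q=\hat\eta^{\mu\nu}\zeta_\mu\zeta_\nu .$$
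Thus $\|A-A^*\|_{L^2\to L^2}\le Cj^C$.

The coefficients of $\mathcal P$ involve at most two derivatives of $u$. For $|\alpha|\le s$, Leibniz's rule and interpolation give
$$\|[\partial^\alpha,A]f\|_{L^2}\le C_sj^{C_s}\big(\|f\|_{H^s}+\|u\|_{C^{s+3}}\|f\|_{L^2}\big).$$
The energy estimate for first-order hyperbolic systems now yields
$$\|e^{-i\tau A}f\|_{H^s}\le K_s(j)\big(\|f\|_{H^s}+\|u\|_{C^{s+3}}\|f\|_{L^2}\big)\qquad(|\tau|\le Cj). \tag{4}$$

**Step 3: the Hamilton flow.** Let $a_0,q_0$ be the symbols for $u=0$. The cones $q_0=0$ and $\hat q=0$ are disjoint. On the first $\partial_{\zeta_t}a_0\ne0$, and on the second $\partial_{\zeta_x}a_0\ne0$. So there is $c_1>0$ such that
$$|(\partial_{\zeta_x}a_0,\partial_{\zeta_t}a_0)|\ge c_1\quad\text{whenever }|a_0|\le c_1|\zeta| .$$
Put $T=20j/c_1$, and let $\Phi_\tau$ be the Hamilton flow of $a$ on $S^*Z$. For $|\tau|\le T+1$, Hamilton's equations show that $\zeta/|\zeta|$ changes by $O(\varepsilon_0j^{-3})$, and that
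$$z(\tau)=z(0)+\tau\,\partial_\zeta a_0(\zeta(0))+O(\varepsilon_0j^{-2}).$$
Define
$$\Gamma_\pm=\{1/j\le x\le2,\ |t|\le3j,\ \pm\partial_{\zeta_x}a_0\ge-\varepsilon_0j^{-3}\}\subset S^*Z.$$
If $\varepsilon_0$ is small, every trajectory starting in $\Gamma_\pm$ has two properties.

(i) For $0\le\pm\tau\le T+1$, it stays in $x\ge\frac1j-\frac1{8j^2}$.

(ii) For $T\le\pm\tau\le T+1$, either $|a|\ge\frac12c_1|\zeta|$, or $z(\tau)$ is at distance at least $1$ from $\Omega\cap\{x\ge\frac1{j+1}\}$.

**Step 4: propagation.** Take order-zero multipliers with $\chi_++\chi_-=1$ and seminorms polynomial in $j$, such that $\pm\partial_{\zeta_x}a_0\ge-\varepsilon_0j^{-3}$ on $\operatorname{supp}\chi_\pm\cap\{|\zeta|\ge1\}$. Put
$$f_\pm(\tau)=e^{-i\tau A}\chi_\pm(D)\operatorname{Ext}E.$$
Suppose $|\tau|\le T+1$, and $B$ is a pseudodifferential operator of order zero with seminorms $K(j)$, whose symbol vanishes within distance $1/K(j)$ of $\Phi_\tau\Gamma_\pm$. We claim that
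$$\|Bf_\pm(\tau)\|_{H^\ell}\le K(j)\|E\|_0 . \tag{5}$$

This is propagation of singularities. We recall the proof to check the constant. Choose cutoffs $b_1,\dots,b_\ell$ on $S^*Z$ that vanish near $\Gamma_\pm$ and equal $1$ outside a sufficiently small neighbourhood of it, of size $1/K(j)$. Arrange that $b_{p-1}=1$ near $\operatorname{supp}b_p$. Let $B_0=1$, and let $B_p(\tau)$ quantise $b_p\circ\Phi_{-\tau}$. By Gronwall's inequality, the derivatives of the flow up to any fixed order are bounded by $K(j)$.

Since $a$ and $b_p$ are scalar, the commutator $[\partial_\tau+iA,B_p]$ has order $-1$. It is microsupported where the symbol of $B_{p-1}$ is $1$. By pseudolocality, $\|B_p(0)f_\pm(0)\|_{H^\ell}\le K(j)\|E\|_0$. Duhamel's formula and (4) therefore give
$$\sup_\tau\|B_pf_\pm\|_{H^p}\le K(j)\big(\sup_\tau\|B_{p-1}f_\pm\|_{H^{p-1}}+\|E\|_0\big).$$
Induction proves (5), since $B(1-B_\ell)$ is smoothing. The cutoffs enter only through polynomials in finitely many of their seminorms. Only finitely many derivatives of $u$ are used here and in the elliptic estimate below. This fixes $r$.

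**Step 5: solving in one layer.** Take $\varrho\in C_c^\infty((-T-1,T+1))$ equal to $1$ on $[-T,T]$, with derivatives bounded uniformly in $j$. Put
$$U=i\sum_\pm\int_0^{\pm\infty}\varrho(\tau)f_\pm(\tau)\,d\tau,\qquad S=\sum_\pm\int_0^{\pm\infty}\varrho'(\tau)f_\pm(\tau)\,d\tau .$$
Then $AU=\operatorname{Ext}E+S$. By (i) and (5), the $H^\ell$ norm of $U$ in $x<\frac1j-\frac1{6j^2}$ is at most $K(j)\|E\|_0$.

Integration by parts in $\tau$ gives $\|A^\ell S\|_{L^2}\le K(j)\|E\|_0$. By ellipticity, this bounds $S$ in $H^\ell$ microlocally where $|a|\ge c_1|\zeta|/4$. In the remaining directions, (ii) and (5) apply. So the $H^\ell$ norm of $S$ on $\Omega\cap\{x\ge\frac1{j+1}\}$ is at most $K(j)\|E\|_0$.

Let $\phi(x)$ equal $1$ on $[\frac1j-\frac1{4j^2},\frac2j]$ and be supported in $[\frac1{j+1},\frac3j]$. Put $W=\operatorname{Re}\langle D\rangle^{-3}U$ and $V=\mathcal N_u(\phi W)$. In $\Omega$,
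$$\mathcal L_uV=\phi E+\phi\operatorname{Re}S+[\mathcal P,\phi]W=E-R-E'.$$
Here $-R$ is the sum of $\phi\operatorname{Re}S$ and the part of the commutator supported in $x<1/j$. The remainder $E'$ lives in $x\ge2/j\ge1/(j-1)$. The operators $\mathcal N_u$ and $[\mathcal P,\phi]$ have order three, so the preceding bounds and (4) give
$$\|R\|_\ell\le K(j)\|E\|_0,\qquad[V]_s+[E']_s\le K_s(j)[E]_s .$$
Define recursively $P_jE=V+P_{j-1}E'$ and $R_jE=R+R_{j-1}E'$. The resulting constants are products of at most $j$ factors $K_s(j)$, so they have the required form. ∎

## 5. The perturbed linear problem

Constants $d$ and $\varepsilon_1$, depending only on $n$, are fixed below. For $k\ge3$, call $u\in H^\infty(Z)$ *$k$-admissible* if it lives in $x\ge1/k$ and
$$|\partial^\alpha u|\le\varepsilon_1e^{-2x^{-d}}\qquad(x>0,\ |\alpha|\le r).$$
Put $\|E\|_*=\|e^{x^{-d}}E\|_0$.

**Proposition 7.** *For $d$ large and then $\varepsilon_1$ small, the following holds. Let $u$ be $k$-admissible, and let $E\in H^\infty(\Omega)$ live in $x\ge1/k$. Then there are $\sigma\in\mathcal S_k$ and $V^\sharp,V^\flat$ living in $x\ge1/(k+2)$ such that $\mathcal L_u(V^\sharp+V^\flat)=E+\beta_k^2\sigma$ and*
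$$|\sigma|_{\mathcal S}\le C\|E\|_*,\qquad\|V^\sharp\|_s\le K_s(k)[E]_s,\qquad\|V^\flat\|_3\le K(k)\|E\|_0 .$$
*The constant $C$ does not depend on $k$.*

*Proof.* Let $f\in L^2(\Omega)$ live in $x\ge1/k$. Use a smooth partition of unity in $x$ to write $f=\sum_{j=2}^kf_j$, with $f_j$ supported in $1/j\le x\le3/j$. Then $\|f_j\|_0\le e^{-(j/3)^d}\|f\|_*$.

Put $Pf=\sum P_jf_j$. Apply Lemma 5, with index $j+1$, to each $R_jf_j$. Call the sum of the results $(\tilde Vf,\tilde\sigma f)$. Then
$$\mathcal L_u(P+\tilde V)f=f+\mathcal Kf+\beta_k^2\,\tilde\sigma f,\qquad\mathcal K=(\mathcal L_u-\mathcal L_0)\tilde V .$$
The field $\mathcal Kf$ lives in $x\ge1/k$, because $u$ does.

Choose $d$ larger than the exponents $C$ in the constants $\exp(Cj^C)$ of Lemma 5 and of the bound for $R_j$. Then $\sum_jK(j)e^{-(j/3)^d}<\infty$, and so
$$|\tilde\sigma f|_{\mathcal S}\le C\|f\|_*,\qquad\|\tilde Vf\|_{H^5(\Omega\cap\{x>1/i\})}\le CK(i)\|f\|_* ,$$
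with the same $K(i)$ as in Lemma 5.

The coefficients of $\mathcal L_u-\mathcal L_0$ and their first three derivatives are $O(\varepsilon_1x^{-5}e^{-2x^{-d}})$. Summing over the layers $\frac1i<x<\frac1{i-1}$ gives
$$\|\mathcal Kf\|_*+\|\mathcal Kf\|_3\le C\varepsilon_1\|f\|_* ,$$
uniformly in $k$. For small $\varepsilon_1$, the Neumann series gives $f=(1+\mathcal K)^{-1}E$ with $\|f\|_*\le2\|E\|_*\le K(k)\|E\|_0$. Take
$$\sigma=\tilde\sigma f,\qquad V^\sharp=PE,\qquad V^\flat=\tilde Vf-P\mathcal Kf .$$
The stated bounds follow from those above and Lemma 6. ∎

Gravitational waves can imitate only dust of positive density. The uniformity in $k$ lets us arrange positivity.

**Corollary 8.** *Given $c_0>0$, the following holds if $\varepsilon_1$ is small enough. In the setting of Proposition 7, let $\delta>0$ and $\|E\|_0\le\delta$. Then there are $\rho\in[\delta,K(k)\delta]$, $\sigma\in\mathcal S_k$ with $|\sigma|_{\mathcal S}\le c_0$, and $V^\sharp,V^\flat$ living in $x\ge1/(k+2)$, such that*
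$$\mathcal L_u(V^\sharp+V^\flat)=-E+\rho\beta_k^2(\sigma_*+\sigma),\qquad\|V^\sharp\|_s\le K_s(k)[E]_s,\qquad\|V^\flat\|_3\le K(k)\delta .$$

*Proof.* Put
$$v_*(x)=-2\sigma_*\int_0^xm(x')^{-1}\int_0^{x'}m\beta_k^2\,dx''\,dx'.$$
By (1), $Lv_*=\beta_k^2\sigma_*$. On $1/k\le x\le1$, the tensor $v_*$ and its derivatives are bounded uniformly in $k$. Hence $E_*=(\mathcal L_u-\mathcal L_0)(v_*,0)$ satisfies $\|E_*\|_*+\|E_*\|_3\le C\varepsilon_1$.

Apply Proposition 7 to $-E_*$ and add $(v_*,0)$. This gives $V_*$ with
$$\mathcal L_uV_*=\beta_k^2(\sigma_*+\sigma_1),\qquad|\sigma_1|_{\mathcal S}\le C\varepsilon_1\le c_0/2,\qquad\|V_*\|_3\le K(k).$$
Now apply Proposition 7 to $-E$. Its dust term $\sigma_0$ satisfies $|\sigma_0|_{\mathcal S}\le K(k)\delta$. Choose $\rho\in[\delta,K(k)\delta]$ with $|\sigma_0|_{\mathcal S}\le c_0\rho/2$. Add $\rho V_*$ to $V^\flat$, and take $\sigma=\sigma_1+\sigma_0/\rho$. ∎

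## 6. Replacing the dust by gravitational waves

**Proposition 9.** *There are $c_0>0$ and $0<\gamma<1/2$, depending only on $n$, with the following property. Let $N\ge1$, $\lambda\ge K_N(k)$ and $\lambda^{-N}\le\rho\le1$. Let $\sigma\in\mathcal S_k$ satisfy $|\sigma|_{\mathcal S}\le c_0$. Then there is a smooth symmetric tensor $w$, vanishing for $x\notin\operatorname{supp}\beta_k$, such that*
$$\|w\|_{C^s(\Omega)}\le K_{s,N}(k)\sqrt\rho\,\lambda^{s-1/2},\qquad\|\mathcal E(w)+\rho\beta_k^2(\sigma_*+\sigma)\|_0\le K_N(k)\rho\lambda^{-2\gamma}.$$

*Proof.* Write $\beta=\beta_k$ and $\mu=\lambda^{2\gamma}$. Let $O_*(f)$ denote a quantity bounded on $\Omega$ by $K_N(k)\mu^Cf$, with $C=C(n)$. Only finitely many exponents $C$ occur. We choose $\gamma$ so small that $\mu^{C+n+5}\le\lambda^{1/10}$ for all of them. Note that $|t|\le2(k+2)$ in the part of $\Omega$ where $\beta\ne0$.

**Step 1: positive dust.** Write $\sigma$ as in (3), with $\sum c_J(1+|\xi_J|)\le2c_0$. Discard the terms with $|\xi_J|>\mu$, at a cost $O(\mu^{-1})$. For the remaining terms, if $c_0$ is small,
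$$\sigma_*-\sum_Jc_J\,l_J\otimes l_J=\sum_a2c^a\,l^a\otimes l^a\qquad\text{with }\tfrac14\le c^a\le1 .$$
Add $n_0$ new indices $J$, called *basic*, with $(c_J,\xi_J,\varphi_J,l_J)=(c^a,0,0,l^a)$. Then
$$\sigma_*+\sigma=\sum_Jc_J\big(1+\cos(\xi_J\cdot y+\varphi_J)\big)\,l_J\otimes l_J+O(\mu^{-1}). \tag{6}$$
There are at most $Ck^2\mu^n\le\mu^{n+1}$ terms, and $\sum c_J\le C$.

**Step 2: frequencies.** Write $l_J=dt+\omega_J\cdot dy'$. Since $n\ge3$, the sphere $S^{n-2}$ has positive dimension. We can therefore choose, one at a time, unit vectors $\tilde\omega_J$ with
$$|\tilde\omega_J-\omega_J|\le\mu^{-2},\qquad|\tilde\omega_J-\tilde\omega_{I}|\ge\mu^{-n-4}\quad(I\ne J).$$
Put $\tilde l_J=dt+\tilde\omega_J\cdot dy'$. For $\nu\in\mathbb Z^{n-1}$, let $\theta(\nu)=|\nu|dt+\nu\cdot dy'$. Choose lattice points $\nu_J=\lambda\tilde\omega_J+O(1)$, and set
$$\theta_J=\theta(\nu_J),\qquad\theta_J'=\theta(\nu_J+\xi_J').$$
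The condition $l_J\perp\xi_J$ says that $\xi_{J,0}=\omega_J\cdot\xi'_J$. Hence
$$\theta_J'-\theta_J=\xi_J+O(\mu^{-1})\,dt. \tag{7}$$

**Step 3: linear waves in the layer.** Fix $\nu$ with $|\nu|\sim\lambda$, and a unit covector $p\perp\nu$ in the $y'$ directions. Suppose a one-form $A$ is orthogonal to $p$ and invariant under translation along $p$. Then (1) gives
$$L(p\odot A)=-\tfrac12\,p\odot M,\qquad M_\alpha=m^{-1}\partial^\beta\big(m(\partial_\beta A_\alpha-\partial_\alpha A_\beta)\big).$$
For $\psi=e^{i\theta(\nu)\cdot y}f(x,t)$, take
$$A=A[\psi]:=\psi\,dx+i|\nu|^{-2}\,m^{-1}\partial_x(m\psi)\;\nu\cdot dy' .$$
Then $\partial^\alpha(mA_\alpha)=0$. With $\mathcal D^*=\partial_x\,m^{-1}\partial_x\,m$, it follows that $M=A[(\mathcal D^*+\Box_y)\psi]$.

Now choose
$$f=\sum_{a=0}^{\lceil N\rceil}|\nu|^{-a}f_a,\qquad f_0=\beta,\qquad f_{a+1}=\frac1{2i}\int_0^t(\mathcal D^*-\partial_t^2)f_a\,dt.$$
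All the $f_a$ vanish for $x\notin\operatorname{supp}\beta$. The tensor $W=p\odot A[\psi]$ satisfies
$$LW=O_*(\lambda^{-N}),\qquad W=e^{i\theta(\nu)\cdot y}(\beta\,\mathsf e+\lambda^{-1}\mathsf b),\qquad\mathsf e=p\odot dx,$$
where $\|\mathsf b\|_{C^s(\Omega)}\le K_{s,N}(k)$.

Let $W_J,W_J'$ be these waves for $\theta_J,\theta_J'$. Choose their covectors $p$ to differ by $O(\mu/\lambda)$, and to be equal when $J$ is basic. Define
$$w_1=\lambda^{-1}\sum_J\sqrt{2\rho c_J}\,\operatorname{Re}\big(W_J+e^{i\varphi_J}W_J'\big).$$
Then $Lw_1=O_*(\rho/\lambda)$.

**Step 4: quadratic terms.** Let $Q$ be the symmetric bilinear quadratic part of the contravariant Einstein tensor at $\eta$. Each of its terms contains two derivatives. So, modulo $O_*(\rho/\lambda)$, we may compute $Q(w_1,w_1)$ by dropping $\mathsf b$ and treating $\beta$ as a constant. The waves then become exact plane-wave solutions of $G'v=0$.

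*Different indices.* The interaction of waves with indices $I\ne J$ consists of terms $\beta^2Te^{i\zeta\cdot y}$, where $T=O(\rho)$ is constant and $\zeta=\pm\theta(\nu)\pm\theta(\tilde\nu)$. The quadratic part of the Bianchi identity gives $\zeta_\alpha T^{\alpha\beta}=0$. By the separation of the directions,
$$|\zeta^2|=|\nu||\tilde\nu|\,\Big|\frac\nu{|\nu|}-\frac{\tilde\nu}{|\tilde\nu|}\Big|^2\ge c\lambda^2\mu^{-2n-8}.$$
Applying $L$ to the corrector
$$-\frac2{\zeta^2}\,\beta^2\Big(T-\frac{\operatorname{tr}T}{n-1}\,\eta\Big)e^{i\zeta\cdot y}$$
cancels this term modulo $O_*(\rho/\lambda)$.

*Equal indices.* Let $s=\theta\cdot y$ be a null phase. A plane wave with transverse metric $\mathsf g(s)$ has
$$\operatorname{Ric}=\Big(-\tfrac12\operatorname{tr}(\mathsf g^{-1}\ddot{\mathsf g})+\tfrac14\operatorname{tr}\big((\mathsf g^{-1}\dot{\mathsf g})^2\big)\Big)\theta\otimes\theta .$$
Since $\operatorname{tr}\mathsf e=0$ and $\operatorname{tr}\mathsf e^2=2$, this gives $Q(f\mathsf e,f\mathsf e)=(f\ddot f+\frac12\dot f^2)\,\theta\otimes\theta$ for $f=f(s)$. For $f=\operatorname{Re}(ze^{is})$, the coefficient is $-\frac14|z|^2-\frac34\operatorname{Re}(z^2e^{2is})$.

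The coefficient of $Q$ on a pair of plane waves is a polynomial in their frequencies and polarisations. Within the pair $J$, these differ by a relative amount $O(\mu/\lambda)$. So, with $Z_J=e^{i\theta_J\cdot y}+e^{i\theta_J'\cdot y+i\varphi_J}$, the index $J$ contributes
$$\rho c_J\beta^2\big(-\tfrac12|Z_J|^2-\tfrac32\operatorname{Re}Z_J^2\big)\,\tilde l_J\otimes\tilde l_J+O_*(\rho/\lambda).$$
The frequencies in $Z_J^2$ are tangential and equal $2\lambda\tilde l_J+O(\mu)$. For tangential $\zeta$,
$$G'(e^{i\zeta\cdot y}dx^2)=\tfrac12(\zeta\otimes\zeta-\zeta^2\eta_{\tan})e^{i\zeta\cdot y}.$$
Therefore applying $L$ to the corrector $\frac34\lambda^{-2}\rho c_J\beta^2\operatorname{Re}(Z_J^2)\,dx^2$ cancels the $Z_J^2$ term modulo $O_*(\rho/\lambda)$.

**Step 5: conclusion.** Let $w_2$ be the sum of all the correctors. It is real. Put $w=w_1+w_2$. Then
$$|\partial^sw_1|\le K_{s,N}(k)\mu^C\sqrt\rho\,\lambda^{s-1},\qquad|\partial^sw_2|\le K_{s}(k)\mu^C\rho\,\lambda^{s-2}, \tag{8}$$
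which proves the first estimate. Moreover,
$$|\mathcal E(w)-Lw-Q(w,w)|\le K(k)\big(|w|^2+|w||\partial w|+|w||\partial w|^2+|w|^2|\partial^2w|\big).$$
By (8), this expression, $Q(w_1,w_2)$ and $Q(w_2,w_2)$ are all $O_*(\rho/\lambda)$. Hence
$$\mathcal E(w)=-\rho\beta^2\sum_Jc_J\big(1+\cos((\theta_J'-\theta_J)\cdot y+\varphi_J)\big)\,\tilde l_J\otimes\tilde l_J+O_*(\rho/\lambda).$$
By (6), (7) and $\sum c_J\le C$, this differs from $-\rho\beta^2(\sigma_*+\sigma)$ by at most $K_N(k)\rho/\mu$. ∎

We now fix $\varepsilon_1$ so that Corollary 8 holds with this $c_0$.

## 7. The iteration

Fix an even cutoff $\chi\in C_c^\infty(\mathbb R^{n+1})$ equal to $1$ near $0$. Let $\phi_k(x)$ vanish for $x\le\frac1{k+3}$ and equal $1$ for $x\ge\frac1{k+2}$, with $|\phi_k^{(s)}|\le C_sk^{2s}$. For $\lambda'\ge k^2$ and $f$ living in $x\ge\frac1{k+2}$, put
$$\mathcal Jf=\phi_k\,\chi(D/\lambda')\operatorname{Ext}f.$$
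There are constants $A_s$, depending only on $s$ and $n$, such that for $S\ge s$,
$$\|\mathcal Jf\|_{H^s(Z)}\le A_s\lambda'^s\|\operatorname{Ext}f\|_{L^2},\qquad\|\mathcal Jf-f\|_s\le K_S(k)\lambda'^{\,s-S}\|f\|_S. \tag{9}$$

**Proposition 10.** *There is $N_0$ such that each $N\ge N_0$ has a threshold $K_N^*(k)=\exp(C_Nk^{C_N})$ with the following property. Let $\lambda\ge K_N^*(k)$, and put $\delta=\lambda^{-N}$ and $\lambda'=\lambda^{1+\gamma/(2N)}$. Suppose $u$ is $k$-admissible, $H$ lives in $x\ge1/k$, and*
$$\|(u,H)\|_{H^s(Z)}\le A_s\lambda^s\ \text{ for all }s,\qquad\|F(u,H)\|_0\le\delta .$$
*Then there is an increment $\Delta$, living in $x\ge1/(k+3)$, such that*
$$\|\Delta\|_{H^s(Z)}\le A_s\delta^{1/3}\lambda'^s\ \text{ for all }s,\qquad\|F((u,H)+\Delta)\|_0\le\delta\lambda^{-\gamma}, \tag{10}$$
$$\|\Delta-(w,0)\|_{C^3(\Omega)}\le\delta^{3/4}. \tag{11}$$
*Here $w$ is a wave from Proposition 9, with $\delta\le\rho\le K(k)\delta$.*

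*Proof.* Throughout, $N_0$ and then $C_N$ are taken large.

Let $E=F(u,H)$. The usual product estimates give $[E]_s\le K_s(k)\lambda^{s+n+5}$. Take $\rho$, $\sigma$ and $V=V^\sharp+V^\flat$ from Corollary 8, and then $w$ from Proposition 9. Define
$$\Delta=\mathcal J\big(V+(w,0)\big).$$
Since $\|V\|_0\le K(k)\delta$ and $\|w\|_0\le K_N(k)\delta^{1/2}$, the first bound in (10) follows from (9).

By (9), each of $\|(\mathcal J-1)V^\sharp\|_{n+4}$ and $\|(\mathcal J-1)w\|_{n+4}$ is at most
$$K_{S,N}(k)\,\lambda'^{\,n+4-S}\lambda^{S+n+5}\le K_{S,N}(k)\,\lambda^{3n+13-S\gamma/(2N)}.$$
We choose $S=S(N)$ so that this is at most $\delta^2$. Also $\|(\mathcal J-1)V^\flat\|_2\le K(k)\delta/\lambda$. So $V'=\Delta-(w,0)=\mathcal JV+((\mathcal J-1)w,0)$ satisfies
$$\|V'-V\|_2\le K(k)\delta/\lambda,\qquad\|V'\|_{C^3(\Omega)}\le K(k)\delta\lambda'^{\,n+4}\le\delta^{3/4}.$$
This proves (11).

The supports of $u$ and $w$ are disjoint, so $F(u+w,H)=E+\mathcal E(w)$. Taylor's formula gives
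$$F((u,H)+\Delta)=\big(E+\mathcal L_uV+\mathcal E(w)\big)+\mathcal L_u(V'-V)+\mathcal R,$$
where
$$\|\mathcal R\|_0\le K(k)\big(\|w\|_{C^2}+\|V'\|_{C^2}\big)\|V'\|_{C^2}\le K_N(k)\lambda^2\delta^{5/4}.$$
The first bracket equals $\rho\beta_k^2(\sigma_*+\sigma)+\mathcal E(w)$, which Proposition 9 bounds. The total is at most $K_N(k)\delta\lambda^{-2\gamma}\le\delta\lambda^{-\gamma}$. ∎

Enlarging $N_0$ and the thresholds, we may also assume that
$$\lambda\ge2^k,\qquad\lambda^{\gamma/2}\ge8,\qquad\|\Delta\|_{C^r(Z)}\le\lambda^{-1}\le2^{-k}\varepsilon_1e^{-2(k+3)^d}. \tag{12}$$

**Proof of Theorem 1(a).** Stage $i\ge1$ uses $k=3i$ and parameters $\lambda_i$, $N_i$ and $\delta_i=\lambda_i^{-N_i}$. Call a triple $(i,\lambda,N)$ *safe* if
$$\Big(1+\frac\gamma{2N}\Big)^a\log\lambda\ \ge\ \log K_N^*\big(3(i+a)\big)\qquad\text{for all integers }a\ge0 .$$
The right side grows polynomially in $a$, so every triple with $\lambda$ large enough is safe.

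Start with $(u_1,H_1)=(0,0)$ and a safe triple $(1,\lambda_1,N_1)$, with $N_1\ge N_0$. At stage $i$, add the increment $\Delta_i$ of Proposition 10, and put $\lambda_{i+1}=\lambda_i'$. Put $N_{i+1}=N_i+\gamma/4$ if this gives a safe triple. Otherwise put $N_{i+1}=N_i$, which always does.

The hypotheses of Proposition 10 persist:

- The error bound follows from (10), since $(N+\frac\gamma4)(1+\frac\gamma{2N})\le N+\gamma$.
- Admissibility follows by summing (12).
- The $H^s$ bounds follow by summing (10), since $\delta_{i+1}\le\delta_i/8$ and $\sum\delta_i^{1/3}\le1$.

We claim that $N_i\to\infty$. If $N_i$ were eventually equal to $N$, then $\log\lambda_i$ would grow exponentially in $i$. But $\log K^*_{N+\gamma/4}(3i)$ grows polynomially, so the larger value would eventually be safe, a contradiction.

Now $\|\Delta_i\|_{H^s}\le A_s\lambda_i^{2s-N_i/3}$, so $\sum\Delta_i$ converges in every $H^s(Z)$. The limit $(u,H)$ is smooth, lives in $x\ge0$, and satisfies $F(u,H)=0$ in $\Omega$. By Lemma 4, $\mathcal E(u)=0$. Taking $N_1$ large makes $u$ as small as desired in a given $C^s$ norm. ∎

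## 8. Curvature and absence of symmetries

Let $\mathcal W$ be the $(1,3)$ Weyl tensor of $\bar g$, which is also that of $g$. It is smooth and vanishes on $\Sigma$.

**Lemma 11.** *Let $X$ be a vector field near a point of $\Sigma$, of class $C^1$ in $x\ge0$. Suppose the components of $\mathcal W$ satisfy $|X^\alpha\partial_\alpha\mathcal W|\le C|\mathcal W|$ there. Then the tangential components of $X$ vanish on $\Sigma$ near that point.*

*Proof.* Consider the layer $\operatorname{supp}\beta_k$ of a late stage, with the notation of §6. Constants may now depend on $X$ and on the test function below.

The earlier increments and the later waves vanish in this layer. By (11) and $\delta_{i+1}\le\delta_i/8$, we have $u=w+O(\delta^{3/4})$ in $C^3$ there. Recall that $\delta\le\rho\le K(k)\lambda^{-N}$ with $N$ large. By (8), the contributions of $w_2$, of $u-w$, and of the nonlinear terms to $\mathcal W$ and $\partial\mathcal W$ are $O(\sqrt\rho)$. Therefore
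$$\mathcal W=\lambda\sqrt\rho\,\Big(\beta\sum_\theta\mathsf w_\theta e^{i\theta\cdot y}+O_*(\lambda^{-1})\Big),$$
$$X^\alpha\partial_\alpha\mathcal W=\lambda^2\sqrt\rho\,\Big(i\beta\sum_\theta\frac{\theta(X)}\lambda\,\mathsf w_\theta e^{i\theta\cdot y}+O_*(\lambda^{-1})\Big).$$
Here $\theta$ runs over the distinct frequencies among $\pm\theta_J,\pm\theta_J'$. The tensors $\mathsf w_\theta$ are constant, and $\sum|\mathsf w_\theta|=O_*(1)$.

If $J$ is basic, then $|\mathsf w_{\theta_J}|\ge c>0$. Indeed $c_J\ge1/4$, and the linearised plane wave $\mathsf e\,e^{i\theta(\nu)\cdot y}$ has zero Ricci tensor and a curvature component $(t,x,t,p)$ of modulus $|\nu|^2/2$.

Evaluate at a maximum point $x_k$ of $\beta$. The normalisation of $\beta$ gives $\beta(x_k)\ge1/K(k)$. The hypothesis then implies
$$\sum_\theta\lambda^{-1}\theta(X)\,\mathsf w_\theta e^{i\theta\cdot y}=O_*(\lambda^{-1})\qquad\text{at }x=x_k .$$
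Let $J$ be the basic index with $l_J=l^a$. Multiply by $f(y)e^{-i\theta_J\cdot y}$, where $f$ is a fixed test function supported near the given point, and integrate in $y$. Every other frequency is at distance at least $c\lambda\mu^{-n-4}$ from $\theta_J$. One integration by parts in those terms gives
$$\int f(y)\,\lambda^{-1}\theta_J(X)(x_k,y)\,dy=O_*(\lambda^{-1}).$$
As the stage tends to infinity, the right side tends to zero by the choice of $\gamma$ and of the thresholds. Also $x_k\to0$ and $\theta_J/\lambda\to l^a$. Hence $l^a(X)=0$ on $\Sigma$ for every $a$. The $l^a$ span the tangential covectors, because their squares span the trace-free tensors. ∎

**Proof of Theorem 1(b).** If $\mathcal W$ vanished near a point of $\Sigma$, then $X=\partial_t$ would contradict Lemma 11. ∎

**Proof of Theorem 1(c).** A Killing field $X$ preserves $\mathcal W$, so locally $|X^\alpha\partial_\alpha\mathcal W|\le C|\mathcal W|$. By Lemma 11, its tangential components vanish on $U\cap\Sigma$.

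Suppose $X^x\ne0$ at some point of $U\cap\Sigma$. Then every nearby point of $\Omega$ is joined to $\Sigma$ by an integral curve of $X$. Since $\mathcal W|_\Sigma=0$, Gronwall's inequality gives $\mathcal W=0$ along these curves. This contradicts (b). ∎

## 9. The corollaries and their sharpness

Corollary 2 is the case $\kappa=0$, since no nonzero Minkowski Killing field vanishes on an open piece of $\Sigma$.

For Corollary 3, take $\kappa=1$. The Fefferman–Graham defining function for the flat boundary metric is $e^fx$, where
$$2\langle dx,df\rangle_{\bar g}+x|df|_{\bar g}^2=(1-|dx|_{\bar g}^2)/x,\qquad f|_\Sigma=0 .$$
This is a noncharacteristic first-order equation whose right side vanishes to infinite order on $\Sigma$. So $f$ also vanishes to infinite order, and the Fefferman–Graham coordinates agree with $(x,y)$ to infinite order. The expansion of $g$ is thus that of $x^{-2}\eta$. The remaining assertions follow from Theorem 1(b) and (c).

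**Sharpness at a finite boundary.** The theorem of Ionescu–Klainerman [IK] states the following. On a Ricci-flat manifold, a Killing field on $\{h<0\}$ extends across any regular boundary point at which $\nabla^2h(Y,Y)<0$ for all nonzero null vectors $Y$ tangent to the boundary.

The function $h=x-\varepsilon t^2$ satisfies this for every $\varepsilon>0$. So a vacuum metric equal to $\eta$ on $\{x\le\varepsilon t^2\}$ is maximally symmetric, and hence flat, near the origin. Corollary 2 shows that this fails at $\varepsilon=0$.

**Sharpness at infinity.** A relatively compact boundary domain $D$ satisfies the GNCC if there is a function $f$, positive in $D$ and zero on $\partial D$, such that $f^{-1}\nabla^2f+\mathrm P$ is uniformly positive in null directions. Here $\mathrm P$ is the Schouten tensor of the boundary metric. Holzegel and Shao [HS] prove that vacuum metrics with the same boundary metric and the same undetermined Fefferman–Graham coefficient on such a domain are isometric near it.

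On the boundary $\mathbb R\times S^{n-1}$ of global AdS, let $t$ now denote global time, and let $\vartheta$ be the distance from a pole. The Poincaré boundary is the diamond $\mathscr P=\{|t|+\vartheta<\pi\}$. Put
$$f_\varepsilon=(1+2\varepsilon)\cos t+\cos\vartheta+\varepsilon,\qquad D_\varepsilon=\{|t|<\pi,\ f_\varepsilon>0\}.$$
Along null geodesics parametrised by $t$, we have $\mathrm P=1$ on the tangent vector and $\ddot f_\varepsilon+f_\varepsilon=\varepsilon$. Also $f_\varepsilon<0$ at $|t|=\pi$. So $D_\varepsilon$ satisfies the GNCC.

For small $\varepsilon$, the domain $D_\varepsilon$ contains any given point of $\mathscr P$ and lies in any given neighbourhood of $\overline{\mathscr P}$. Consequently, pure AdS data on a neighbourhood of $\overline{\mathscr P}$ force the metric to be AdS near every point of $\mathscr P$. By Corollary 3, pure AdS data on $\mathscr P$ itself do not force this near any point.

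## References

[A] S. Alexakis, *Unique continuation for the vacuum Einstein equations*, arXiv:0902.1131.

[AB] S. Alinhac, M. S. Baouendi, *A non uniqueness result for operators of principal type*, Math. Z. 220 (1995).

[AH] M. Anderson, M. Herzlich, *Unique continuation results for Ricci curvature and applications*, J. Geom. Phys. 58 (2008); erratum, 60 (2010).

[B] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008).

[CB] Y. Choquet-Bruhat, *Construction de solutions radiatives approchées des équations d'Einstein*, Comm. Math. Phys. 12 (1969).

[CD] P. T. Chruściel, E. Delay, *Unique continuation and extensions of Killing vectors at boundaries for stationary vacuum space-times*, arXiv:1102.0114.

[CS] A. Chatzikaleas, A. Shao, *A gauge-invariant unique continuation criterion for waves in asymptotically Anti-de Sitter spacetimes*, Comm. Math. Phys. 395 (2022).

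[DH] J. J. Duistermaat, L. Hörmander, *Fourier integral operators II*, Acta Math. 128 (1972).

[GS] S. Guisset, A. Shao, *On counterexamples to unique continuation for critically singular wave equations*, arXiv:2308.03525.

[HL] C. Huneau, J. Luk, *High-frequency backreaction for the Einstein equations under polarized U(1)-symmetry*, Duke Math. J. 167 (2018).

[HS] G. Holzegel, A. Shao, *The bulk-boundary correspondence for the Einstein equations in asymptotically Anti-de Sitter spacetimes*, arXiv:2207.14217.

[I] R. Isaacson, *Gravitational radiation in the limit of high frequency II*, Phys. Rev. 166 (1968).

[IK] A. Ionescu, S. Klainerman, *On the local extension of Killing vector-fields in Ricci flat manifolds*, J. Amer. Math. Soc. 26 (2013).

[KR] Á. Kovács, H. Reall, *Well-posed formulation of Lovelock and Horndeski theories*, Phys. Rev. D 101 (2020).

[LLZ] Z. Liao, Q. Lü, X. Zhang, *Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk*, arXiv:2610.25327.

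[McG] A. McGill, *Holographic characterisation of locally Anti-de Sitter spacetimes*, arXiv:2111.11155.

[Mé] G. Métivier, *Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems*, Invent. Math. 112 (1993).

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954); *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956).

[S] R. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[T] A. Touati, *The reverse Burnett conjecture for null dusts*, arXiv:2402.17530.
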